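# The Krylov–Safonov estimate fails for nonlocal kinetic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider kinetic equations whose velocity diffusion is a nonlocal operator of order $\alpha$ in non-divergence form, with an even kernel pointwise comparable to that of the fractional Laplacian. We prove that bounded classical solutions have no a priori modulus of continuity. This holds for $0<\alpha<3/2$ in every dimension $d\ge2$, and for $0<\alpha<4/3$ when $d=1$. The proof turns the refined basic coupling of Bao and Wang into a feedback control acting on many scales at once.

## 1. The problem and the result

Write $\Delta_wf(t,x,v)=\frac12[f(t,x,v+w)+f(t,x,v-w)]-f(t,x,v)$. For $x,v\in\mathbb R^d$ and $0<\alpha<2$, consider
$$\partial_tf+v\cdot\nabla_xf=\int_{\mathbb R^d}\Delta_wf\;\frac{a(t,x,v,w)}{|w|^{d+\alpha}}\,dw,\qquad 1\le a\le\Lambda,\quad a\text{ even in }w.\tag{1}$$
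Evenness is the non-divergence symmetry, which the non-cutoff Boltzmann kernel also has. The analogue of the Krylov–Safonov theorem [3] would be an interior Hölder estimate for bounded solutions of (1), depending only on $d,\alpha,\Lambda$. To my knowledge, its validity was open for every $d$ and $\alpha$.

**Previous results.** Hölder estimates hold in all the neighbouring settings.

- Without the transport term, they are due to Bass–Levin [4] and Caffarelli–Silvestre [5]. See Schwab–Silvestre [6] for parabolic equations.
- For nonlocal kinetic equations with a divergence structure, they are due to Imbert–Silvestre [7]. See also Stokols [8].
- For Hölder continuous kernels there are Schauder estimates [9, 10].
- For second-order kinetic equations in non-divergence form, the problem was recorded in [11] and solved affirmatively in 2026. See Hao–Zhang [12] and the exposition [13] of an AI-discovered proof.

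Two related negative results are known. The strong Harnack inequality fails for the fractional Kolmogorov equation [14], and $L^p$ Aleksandrov estimates fail for rough nonlocal elliptic operators [15]. In both settings the Hölder estimate still holds.

We show that it fails for (1). Put $\alpha_1=4/3$, and $\alpha_d=3/2$ for $d\ge2$.

**Theorem.** *Let $d\ge1$ and $0<\alpha<\alpha_d$. There is $\Lambda=\Lambda(d,\alpha)$ with the following property. For every $\eta>0$ there are a coefficient $a$ as in (1), a classical solution $f:[-1,1]\times\mathbb R^{2d}\to[0,1]$ of (1), and a point $z\in\mathbb R^{2d}$ such that*
$$|z|<\eta,\qquad f(0,0)-f(0,z)\ge 9/10 .$$
*Both $a$ and $f$ are $C^1$ in $t$ and $C^\infty$ in the other variables.*

Thus there is no a priori modulus of continuity, even when the equation holds on the whole phase space. In particular, the divergence-type hypotheses of [7] cannot be replaced by evenness, and the second-order theorem does not extend to (1). The range $\alpha_d\le\alpha<2$ is not decided here, and our $\Lambda$ is large.

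**Method and credits.** Bao and Wang [1], building on Luo and Wang [2], couple two Lévy-driven particles through a combination $q$ of their position and velocity differences. Two opposite velocity jumps, made at equal rates, send $q$ to $0$ or to $2q$. This controls the position although only the velocity jumps.

This double-or-nothing move is even, so it is admissible in (1). We use it to lock a single particle onto a lattice of free trajectories, at each of $n$ scales. The particle's law then barely overlaps a typical small translate of itself. Even after a large velocity jump, the position still distinguishes the two. One equation can therefore follow both particles and keep their values apart.

Varying the kernel separately at each jump scale also appears in [15]. The hierarchy is in the spirit of Gács's error correction [16]. The proofs use only standard stochastic calculus.

## 2. A controlled process

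### Parameters

Since $\alpha<\alpha_d$, we can fix $b$ with
$$\max\Big\{\frac12,\frac{\alpha}{2d}\Big\}<b<\min\Big\{1,\;2-\alpha,\;\frac{1+\alpha}2\Big\}.\tag{2}$$
Constants $c,C>0$ depend only on $d,\alpha,b$. We choose three integers in order. First, $m\ge7/\alpha$ is large, as specified in Proposition 5. Next, $L$ is large in terms of $m$. Finally, $n\ge m$ tends to infinity. Put
$$M=2^L,\qquad A=L^2,\qquad \rho=2^{-\lceil bL\rceil},\qquad \delta=M^{-3m-2},$$
$$R_k=M^{-k},\qquad T_k=2^{-\lfloor\alpha Lk\rfloor},\qquad \tau_k=\frac{T_{k+1}}{M\rho}\qquad(k\ge0).$$
All of these except $A$ are powers of $2$. By (2), for large $L$,
$$R_k^\alpha\le T_k<2R_k^\alpha,\qquad \frac{T_k}{M^2}\le\tau_k\le\frac{\rho T_k}{A^2},\qquad \frac{A^4}M\le\rho\le\frac1A,\qquad AM^{\alpha-2}\le\rho.\tag{3}$$

### Lines

A *line* is an affine map $\ell:\mathbb R\to\mathbb R^d$. Define lattices and norms by
$$\mathcal L_k=\{\ell:\ell(T_k\mathbb Z)\subset R_kT_k\mathbb Z^d\},\qquad \|\ell\|_{k,t}=\max\Big\{\frac{|\ell(t)|}{R_kT_k},\frac{|\dot\ell|}{R_k}\Big\}.$$
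Equivalently, $\ell\in\mathcal L_k$ when $\ell(0)\in R_kT_k\mathbb Z^d$ and $\dot\ell\in R_k\mathbb Z^d$. Hence $\mathcal L_k\subset\mathcal L_{k+1}$. Moving $t$ by at most $4T_k$ changes the norm by a factor at most $5$. For $j\le k$,
$$\|\ell\|_{j,t}\le\|\ell\|_{k,t}\le2M^{(1+\alpha)(k-j)}\|\ell\|_{j,t}.\tag{4}$$

### The process

We construct $Z=(X,V)$ with $V_t=0$ for $t\le0$ and $X_t=\int_0^tV_s\,ds$. Its current line is $\ell_t=X_t+(\cdot-t)V_t$. A jump $w$ of $V$ at time $s$ adds $(\cdot-s)w$ to this line. The velocity is the sum of noise and control jumps.

**Noise.** The noise is the symmetric pure jump Lévy process with Lévy measure $\lambda|w|^{-d-\alpha}1_{|w|\le\delta}\,dw$, where $\lambda$ is defined by
$$\lambda\int_{|w|>\delta/M}|w|^{-d-\alpha}\,dw=\frac1{100}.\tag{5}$$
A noise jump has *level* $j\ge0$ if $\delta R_{j+1}<|w|\le\delta R_j$. Such jumps occur at rate at most $1/T_j$.

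**Control.** For $0\le j<n$ and $0\le s\in T_j\mathbb Z$ there is a *round* $(j,s)$, whose jumps have level $j$. At time $s-T_j/2$ we measure
$$q=T_j^{-1}\ell_{s-T_j/2}(s+T_j)=T_j^{-1}X_{s-T_j/2}+\tfrac32V_{s-T_j/2}.$$
Round each coordinate of $q$ down to a multiple of $\rho R_j$, obtaining $\hat q$. Let $\langle y\rangle$ denote the representative of $y$ modulo $R_j\mathbb Z^d$ in $[-R_j/2,R_j/2)^d$. The *error* of the round is $e=\langle\hat q\rangle$. Put $e_i=\langle2^{i-1}e\rangle\in\rho R_j\mathbb Z^d$.

The round has attempts $i=1,\dots,A$. Attempt $i$ has nominal time $p=s+(2i-1)\tau_j$, an odd multiple of $\tau_j$. It carries an exponential variable $E$ of rate $A/(\delta T_j)$, a fair sign $\varsigma$, and a vector $\zeta$ uniform in the ball of radius $\delta R_j$. All these variables and the noise are independent. The attempt's clock *rings* at time $p+E$ if $E\le\delta T_j$, and otherwise never rings.

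Starting from $i=1$, proceed as follows.

- If the clock does not ring, the round stops and fails.
- If it rings, $V$ jumps by $\varsigma e_i+\zeta$.
- After the jump, the round stops and *succeeds* if $\varsigma=-1$. Otherwise it goes to attempt $i+1$, or fails if $i=A$.

The jumps of the round occur in $(s,s+T_j/2)$. Modulo $R_j\mathbb Z^d$, the sum of the vectors $\varsigma e_i$ used so far is $(2^i-1)e$ after $i$ plus signs, and is $-e$ after a success. Rounds fail independently, each with probability at most $2^{-A}+2e^{-A}\le2^{1-A}$. For $s<0$, we regard $(j,s)$ as a successful round with $e=0$ and no jumps.

Let $(\mathcal F_t)$ be generated by the noise and the rings, each ring revealing its own $\varsigma$ and $\zeta$. The control jumps have compensator $\kappa_t(w)\,dw\,dt$, with $\kappa_t$ even. Fix a smooth radial $\phi$ with $1_{|w|\le\sqrt d}\le\phi\le1_{|w|\le2\sqrt d}$. Then
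$$0\le\kappa_t(w)\le\bar\kappa(w):=CA\delta^{-d-1}\sum_{j<n}R_j^{-d-\alpha}\phi(w/R_j).$$
Summing geometric series gives a constant $\Lambda_0$, **independent of $n$**, such that
$$\bar\kappa(w)\le\Lambda_0|w|^{-d-\alpha},\qquad K:=\int\bar\kappa\le\Lambda_0M^{\alpha n}.\tag{6}$$

### Two basic estimates

The *ideal kick* of a control jump is the line $(\cdot-p)\varsigma e_i$. The ideal kick of a noise jump is $0$. Let $G^j_t$ be the sum of the ideal kicks of the level-$j$ jumps made up to time $t$, with $G^j=0$ unless $0\le j<n$. Since $T_{j+1}\in\tau_j\mathbb Z$ and $\rho R_j\tau_j=R_{j+1}T_{j+1}$,
$$G^j_t\in\mathcal L_k\qquad\text{whenever }j<k.\tag{7}$$

Let $V^{>k}$ be the part of $V$ made of jumps of level greater than $k$. It is a square-integrable martingale. For $J=(\sigma,\sigma']$, let $N_k(J)$ count the jumps of level at most $k$ in $J$, and set
$$D_k(J)=R_k^{-1}\operatorname*{osc}_{[\sigma,\sigma']}V^{>k}+M^{-1}N_k(J).$$

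Suppose $J\subset[t-4T_k,t+4T_k]$. Let $H$ be the contribution to $\ell$ of the jumps in $J$ of level at most $k-m$. Then
$$\Big\|\ell_{\sigma'}-\ell_\sigma-\sum_{k-m<j\le k}(G^j_{\sigma'}-G^j_\sigma)-H\Big\|_{k,t}\le CD_k(J).\tag{8}$$
Indeed, levels above $k$ contribute $\int_J(\cdot-s)\,dV^{>k}_s$, which integration by parts bounds in terms of the oscillation. The contribution of a jump of level $j\in(k-m,k]$ differs from its ideal kick by a line with slope at most $\delta R_j$ and value at most $C\delta R_jT_j$ at $t$. That line has norm at most $C\delta M^{3m}\le1/M$.

Now suppose $|J|\le4T_k$. Then $J$ meets at most $6A$ of the disjoint windows $[p,p+\delta T_j]$ of each level $j\le k$. So the integrated intensity of the jumps counted by $N_k(J)$ is at most
$$\sum_{j\le k}\Big(\min\Big\{6A^2,\frac{4AT_k}{\delta T_j}\Big\}+\frac{4T_k}{T_j}\Big)\le CmA^2\le A^3.$$
Hence, for $y\ge0$,
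$$\mathbb E[N_k(J)\mid\mathcal F_\sigma]\le A^3,\qquad \mathbb E[e^{yN_k(J)}\mid\mathcal F_\sigma]\le\exp\big((e^y-1)A^3\big).\tag{9}$$

## 3. Locking onto the lattice

Two successful rounds erase the past modulo $\mathcal L_k$, as in dead-beat control.

**Lemma 1.** *Let $0\le k<n$, $s\in T_k\mathbb Z$, $s-T_k/2\le\sigma\le s+T_k$, and $J=(s-3T_k,\sigma]$. Suppose that the rounds $(k,s-2T_k)$ and $(k,s-T_k)$ succeed, and that $J$ contains no jump of level at most $k-m$. Put $\varepsilon=\rho+D_k(J)$. Then:*

1. *The error of round $(k,s)$ satisfies $|e|\le C\varepsilon R_k$.*
2. *The line $\ell_\sigma-(G^k_\sigma-G^k_s)$ is within $C\varepsilon$ of $\mathcal L_k$ in the norm $\|\cdot\|_{k,s}$.*

*Proof.* Put $T=T_k$. Write $\ell\sim\ell'$ if $\ell-\ell'$ is within $C\varepsilon$ of $\mathcal L_k$. By (7) and (8), the increment of $\ell-G^k$ over any subinterval of $J$ is $\sim0$.

For $s'\in\{s-2T,s-T\}$ define
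$$\Pi_{s'}\ell=\ell-(\cdot-s')\,T^{-1}\ell(s'+T).$$
This linear map keeps the value at $s'$ and makes the value at $s'+T$ zero. It has norm at most $C$ and maps $\mathcal L_k$ into itself.

Replace the nominal times in round $(k,s')$ by $s'$. This changes the sum of its ideal kicks by a line of norm at most $CA^2\tau_k/T\le C\rho$. Since the round succeeds, that sum is $\sim-(\cdot-s')q$, where $q$ is the round's measurement. Therefore
$$\ell_{s'+T/2}\sim\Pi_{s'}\ell_{s'-T/2}.$$
Every line in the range of $\Pi_{s-T}\Pi_{s-2T}$ vanishes at both $s-T$ and $s$, so it is zero. Thus $\ell_{s-T/2}\sim0$, which gives (1). Since $G^k_{s-T/2}=G^k_s$, it also gives (2). ∎

The corrections at fine levels are themselves noise for the coarse levels. The next lemma shows that this noise does not build up.

**Lemma 2.** *For $0\le k\le n$ and every deterministic interval $J=(\sigma,\sigma']$ with $|J|\le4T_k$,*
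$$\mathbb E\big[e^{cD_k(J)/\rho}\mid\mathcal F_\sigma\big]\le C.$$

*Proof.* Let $Q_k(J)$ be the sum of $|w|^2$ over the jumps $w$ of $V^{>k}$ in $J$. We first prove, by downward induction on $k$, that for all such $J$
$$\mathbb E[Q_k(J)\mid\mathcal F_\sigma]\le\rho^2R_k^2.\tag{10}$$
For $k=n$ only noise contributes, and the left side is at most $4T_n\sum_{j>n}\delta^2R_j^2/T_j\le C\delta^2R_n^2$.

Assume (10) for some $k\ge1$, and let $|J|\le4T_{k-1}$. All expectations below are conditional on $\mathcal F_\sigma$. Split $J$ into at most $2M^\alpha$ intervals of length at most $4T_k$. Levels above $k$ then contribute at most $2M^\alpha\rho^2R_k^2$ to the expectation of $Q_{k-1}(J)$. Noise of level $k$ contributes at most $8M^\alpha\delta^2R_k^2$.

If $k<n$, there are also at most $9M^\alpha$ rounds $(k,s)$ that can jump in $J$. At most four have $s<\sigma+3T_k$, and these contribute at most $CAR_k^2$. For any other round, the expected sum of squared jumps, given $\mathcal F_s$, is at most
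$$\sum_{i\ge1}2^{1-i}\Big(\min\{2^{i-1}|e|,\sqrt d\,R_k\}^2+\delta^2R_k^2\Big)\le CR_k|e|+2\delta^2R_k^2.$$
Put $J_s=(s-3T_k,s-T_k/2]\subset J$. Lemma 1 and the bound $|e|\le CR_k$ give
$$|e|/R_k\le C\big(\rho+D_k(J_s)+N_{k-1}(J_s)+1_{\{\text{one of the two preceding rounds fails}\}}\big).$$
By (9), (10) and Doob's inequality, $D_k(J_s)$ has expectation at most $C\rho$. The indicator has expectation at most $2^{2-A}\le\rho$. Also $\sum_sN_{k-1}(J_s)\le3N_{k-1}(J)$, which has expectation at most $3A^3$. Altogether, by (3),
$$\mathbb E[Q_{k-1}(J)\mid\mathcal F_\sigma]\le CR_{k-1}^2\big(M^{\alpha-2}\rho+A^3M^{-2}\big)\le\rho^2R_{k-1}^2.$$
This proves (10).

We finish with the John–Nirenberg argument. By approximation from above with discrete stopping times, (10) remains true when $\sigma$ is replaced by a stopping time with values in $[\sigma,\sigma']$. From any such time, Doob's inequality bounds by $1/4$ the conditional probability that $V^{>k}$ moves by $2\rho R_k$ before $\sigma'$. Its jumps have size at most $\sqrt d\,R_{k+1}\le\rho R_k$. Iterating,
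$$\mathbb P\Big(\sup_J|V^{>k}-V^{>k}_\sigma|>3i\rho R_k\,\Big|\,\mathcal F_\sigma\Big)\le4^{-i}\qquad(i=1,2,\dots).$$
Combine this with (9) by the Cauchy–Schwarz inequality, using $A^3\le M\rho$. ∎

## 4. Late jumps

Fix $t\in[0,1]$. For $0\le k\le n$ put $t_k=T_k\lfloor t/T_k\rfloor$ and $s_k=t_k-3T_k$. For $k>n$ put $s_k=t$. The intervals
$$I_k=(s_k,s_{k+1}]\subset(t-4T_k,t],\qquad0\le k\le n,$$
are consecutive, and $s_0<0$. For $k<n$ we have $t_k-T_k/2\le s_{k+1}\le t_k+T_k$. Thus $I_k$ has the form required in Lemma 1, with $s=t_k$.

Write $D_k=D_k(I_k)$. Let $\Omega_t$ be the event on which both of the following hold:

- $\sum_{k=0}^nD_k\le A\rho\,n/m$.
- For all but at most $n/m$ levels $k<n$, both rounds $(k,t_k-2T_k)$ and $(k,t_k-T_k)$ succeed.

Lemma 2, successive conditioning and the independence of failures give
$$\mathbb P(\Omega_t^c)\le C^{n+1}e^{-cAn/m}+2^n(2^{2-A})^{n/m}\le M^{-2n}.\tag{11}$$
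The last inequality holds for large $L$, because $A=L^2$.

Call a jump in $I_k$ *late* if its level $j$ satisfies $j\le k-m$. Let $g_k$ be the largest value of $k-j$ among the late jumps in $I_k$, or $0$ if there are none. Thus $g_k=0$ or $m\le g_k\le k$. Put $\Gamma_t=\sum_{k=0}^ng_k$.

**Lemma 3.** *For $\gamma\ge0$,*
$$\int_0^1\mathbb P(\Gamma_t\ge\gamma)\,dt\le3^{n+1}M^{-(\alpha-3/m)\gamma}.$$

*Proof.* Fix a possible sequence $(g_k)$. We claim that
$$\int_0^1\mathbb P(\text{this sequence occurs at time }t)\,dt\le\prod_{g_k>0}M^{3-\alpha g_k}.\tag{12}$$
For each $k$ with $g_k>0$, the interval $I_k$ must contain a noise jump or a ring of level $j=k-g_k$. Fix one of these two alternatives for each such $k$.

The noise events are independent of each other and of the clocks. Each has probability at most $4T_k/T_j\le8M^{-\alpha g_k}$.

For a ring event put $r=\max\{T_k,\delta T_j\}$. Then $r\le2M^{-\alpha m}T_j\le\tau_j/20$. The event has probability at most $4AT_k/r$. It is impossible unless $t$ is within $5r$ of an odd multiple of $\tau_j$.

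Two rings of level $j$ are at least $\tau_j>4T_{j+m}$ apart. We may therefore assume that the ring events have distinct levels $j_1<\dots<j_N$, and so are independent. Let $r_i$ be the corresponding values of $r$.

We bound the measure of the set of $t\in[0,1]$ for which there are odd multiples $p_i$ of $\tau_{j_i}$ with $|t-p_i|\le5r_i$ for all $i$. There are at most $1/\tau_{j_1}$ choices of $p_1$. Since $p_i$ is an even multiple of $\tau_{j_{i+1}}$, the difference $p_{i+1}-p_i$ is a nonzero multiple of it. Hence
$$|p_{i+1}-p_i|\le5r_i+\tfrac14\tau_{j_{i+1}}\le5r_i+\tfrac14|p_{i+1}-p_i|,$$
so $|p_{i+1}-p_i|\le7r_i$. This leaves at most $14r_i/\tau_{j_{i+1}}$ choices of $p_{i+1}$. Finally, $p_N$ confines $t$ to an interval of length $10r_N$. The measure is therefore at most $\prod_i14r_i/\tau_{j_i}$.

After integration in $t$, each ring event thus contributes a factor at most $56AT_k/\tau_j\le112AM^{2-\alpha g_k}$. Summing over the alternatives proves (12).

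Summing (12) over all sequences gives, for large $L$,
$$\int_0^1\mathbb E\,M^{(\alpha-3/m)\Gamma_t}\,dt\le\Big(1+\sum_{g\ge m}M^{3-3g/m}\Big)^{n+1}\le3^{n+1}.$$
Now apply Markov's inequality. ∎

## 5. Concentration and overlap

Put
$$\beta=\frac{d\alpha(2b-1)}{1+\alpha}>0.$$
The term $\beta\gamma$ in the next lemma is the kinetic gain. It arises because a late jump disturbs the position much less than the velocity.

**Lemma 4.** *For $t\in[0,1]$ and integers $0\le\gamma\le2n$, there are deterministic Borel sets $\Sigma_{t,\gamma}\subset\mathbb R^{2d}$, increasing in $\gamma$, such that $Z_t\in\Sigma_{t,\gamma}$ on $\Omega_t\cap\{\Gamma_t\le\gamma\}$ and*
$$|\Sigma_{t,\gamma}|\le M^{-2db(n-\gamma)-\beta\gamma+Cn/m}.$$

*Proof.* Work on $\Omega_t\cap\{\Gamma_t\le\gamma\}$. Identify a line $\ell$ with $(\ell(t),\dot\ell)\in\mathbb R^{2d}$. Write $\|\cdot\|_k=\|\cdot\|_{k,t}$, and call a ball for this norm a $k$-ball.

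*Step 1: successive approximations.* For $0\le k\le n+1$ define
$$\xi_k=\ell_{s_k}+\sum_{k-m<j<k}\big(G^j_{s_{j+m}}-G^j_{s_k}\big).$$
Then $\xi_0=0$ and $\xi_{n+1}=\ell_t=Z_t$. Moreover,
$$\xi_{k+1}-\xi_k=\Big[\ell_{s_{k+1}}-\ell_{s_k}-\sum_{k-m<j\le k}\big(G^j_{s_{k+1}}-G^j_{s_k}\big)\Big]+\big(G^k_{s_{k+m}}-G^k_{s_k}\big).$$
The last term involves at most four rounds, so its $k$-norm is at most $CA$. There are at most $MD_k$ late jumps in $I_k$, each contributing a line of $k$-norm at most $CM^{g_k}$. With $y_k=1+\lceil D_k\rceil$, estimate (8) gives
$$\|\xi_{k+1}-\xi_k\|_k\le\begin{cases}CAy_k,&g_k=0,\\ CAy_kM^{1+g_k},&g_k>0.\end{cases}\tag{13}$$
On $\Omega_t$ we have $\sum_ky_k\le5n$.

*Step 2: good levels.* Call $k$ *good* if $k<n$, $g_k=0$, $D_k\le A\rho$, and both rounds $(k,t_k-2T_k)$ and $(k,t_k-T_k)$ succeed. At most $3n/m$ levels with $g_k=0$ are not good.

Let $k$ be good. By (7), modulo $\mathcal L_k$,
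$$\xi_{k+1}\equiv\big[\ell_{s_{k+1}}-(G^k_{s_{k+1}}-G^k_{t_k})\big]+\big[G^k_{s_{k+m}}-G^k_{t_k}\big].$$
By Lemma 1, the first bracket is within $CA\rho$ of $\mathcal L_k$. The second is a partial sum of the ideal kicks of round $(k,t_k)$. It is therefore within $C\rho$ of $\mathcal L_k+(\cdot-t_k)\nu e$, where $e$ is that round's error and
$$\nu\in\{-1\}\cup\{2^i-1:0\le i\le A\}.$$
We have $e\in\rho R_k\mathbb Z^d$, and Lemma 1 gives $|e|\le CA\rho R_k$. Consequently, $\xi_{k+1}$ is within $CA\rho$ of one of $CA^{d+1}$ deterministic cosets of $\mathcal L_k$.

*Step 3: counting.* Fix the sequences $(g_k)$ and $(y_k)$ and the set of good levels. There are at most $C^n$ such patterns. Let
$$U=\bigcup_{g_k>0}\Big\{k-\Big\lceil\frac{g_k}{1+\alpha}\Big\rceil,\dots,k\Big\}\subset\{0,\dots,n\}.$$
At most $2n/m$ of the $g_k$ are nonzero. Hence $U$ has at most $2n/m$ maximal runs of consecutive integers, and
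$$|U|\le\frac{\gamma}{1+\alpha}+\frac{4n}m.\tag{14}$$
Put $h=d(2+\alpha-2b)$. Starting from $\xi_0=0$, we cover the possible values of $\xi_k$ by unit $k$-balls, crossing each run of $U$ in one step. Suppose that $\xi_k$ lies in a given unit $k$-ball.

(a) *Suppose $k\notin U$ is good.* By (13), $\xi_{k+1}$ lies in a given $k$-ball of radius $CA$. A ball of this size contains at most $CA^{2d}$ points of each coset of $\mathcal L_k$. By Step 2, $\xi_{k+1}$ lies in one of $A^C$ given $k$-balls of radius $CA\rho$. Each is covered by $C(A\rho M)^d(A\rho M^{1+\alpha})^d$ unit $(k+1)$-balls. In total, $A^CM^h$ unit balls suffice.

(b) *Suppose $k\notin U$ is not good.* Then $g_k=0$. By (4) and (13), $(My_k)^C$ unit $(k+1)$-balls suffice.

(c) *Suppose $\{k,\dots,k+l-1\}$ is a maximal run of $U$.* For each $i$ in the run, $g_i\le(1+\alpha)(i-k)$. Hence (4) and (13) give
$$\|\xi_{i+1}-\xi_i\|_{k+l}\le CAy_iM^{1+g_i+(1+\alpha)(k+l-i)}\le CAy_iM^{1+(1+\alpha)l}.$$
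The given unit $k$-ball lies in a $(k+l)$-ball of radius $2M^{(1+\alpha)l}$. So the possible values of $\xi_{k+l}$ are covered by $(M\sum_iy_i)^CM^{2d(1+\alpha)l}$ unit $(k+l)$-balls, where the sum is over the run.

Cases (b) and (c) occur at most $5n/m$ times in total. The factors involving the $y_i$ multiply to at most $\exp(C\sum y_i)\le C^n$. Multiply the counts and sum over the patterns. For large $L$, the factors $C^nA^{Cn}$ are at most $M^{n/m}$. Thus $Z_t$ lies in a deterministic union of at most
$$M^{h(n-|U|)+2d(1+\alpha)|U|+Cn/m}$$
unit $(n+1)$-balls, where $|U|$ may be replaced by its upper bound (14) because $2d(1+\alpha)>h$.

Each ball has volume at most $CM^{-d(2+\alpha)n}$. The logarithm to base $M$ of the total volume is therefore at most
$$-2dbn+\Big(2d-\frac h{1+\alpha}\Big)\gamma+\frac{Cn}m=-2db(n-\gamma)-\beta\gamma+\frac{Cn}m.$$
Let $\Sigma_{t,\gamma}$ be this union, taken over all patterns with $\sum g_k\le\gamma$. It increases with $\gamma$. ∎

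For $z=(x,v)$ put $z_t=(x+tv,v)$. The process $Z_t+z_t$ starts at $z$ and has the same velocity jumps as $Z_t$. Define the *overlap*
$$\omega(t,z)=\inf_{S\text{ Borel}}\big[\mathbb P(Z_t\notin S)+\mathbb P(Z_t+z_t\in S)\big].$$
This is the total mass of the minimum of the two laws. It is Borel in $(t,z)$, since indicators can be replaced by a countable family of continuous functions with values in $[0,1]$.

**Proposition 5.** *The integers $m$ and $L$ can be fixed so that, for every $\eta>0$,*
$$\lim_{n\to\infty}M^{\alpha n}\inf_{|z|<\eta}\int_0^1\omega(t,z)\,dt=0.$$

*Proof.* Put $\gamma_*=(1+\frac7{\alpha m})n\le2n$. For $y\in\mathbb R^{2d}$, let $\operatorname{rk}(y)$ be the least integer $\gamma\le\gamma_*$ with $y\in\Sigma_{t,\gamma}$, or $\infty$ if there is none. Take
$$S=\{y:\operatorname{rk}(y)<\operatorname{rk}(y-z_t)\}.$$

On $\Omega_t\cap\{\Gamma_t=\gamma\}$, with $\gamma\le\gamma_*$, we have $\operatorname{rk}(Z_t)\le\gamma$. On this event, $Z_t\notin S$ implies $Z_t-z_t\in\Sigma_{t,\gamma}$. Likewise, $Z_t+z_t\in S$ implies $Z_t+z_t\in\Sigma_{t,\gamma}$.

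The map $z\mapsto z_t$ preserves volume. Averaging over the Euclidean ball $B_\eta$ gives
$$\frac1{|B_\eta|}\int_{B_\eta}\omega(t,z)\,dz\le2\mathbb P(\Omega_t^c)+2\mathbb P(\Gamma_t>\gamma_*)+\frac2{|B_\eta|}\sum_{\gamma\le\gamma_*}\mathbb P(\Gamma_t=\gamma)\,|\Sigma_{t,\gamma}|.$$

Insert the bound of Lemma 4 and integrate in $t$. By (11) and Lemma 3, the first two terms contribute at most
$$2M^{-2n}+2\cdot3^{n+1}M^{-\alpha n-n/m}.$$
This is $o(M^{-\alpha n})$ once $M^{1/m}>3$. By Lemma 3, each of the at most $2n+1$ terms in the sum contributes at most
$$M^{-\alpha n-(2db-\alpha)(n-\gamma)-\beta\gamma+Cn/m}\le M^{-\alpha n-\min\{2db-\alpha,\,\beta\}n+C'n/m}.$$
Here $C'$ depends only on $d,\alpha,b$, and the minimum is positive by (2). Choose $m$ so that $C'/m$ is smaller than this minimum, and then fix $L$ large enough. ∎

## 6. Proof of the theorem

Fix $m$ and $L$ as in Proposition 5. This fixes $\lambda$ and $\Lambda_0$. Let $\eta>0$, and put $\varepsilon=1/(100(1+K))$, with $K$ as in (6).

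**Step 1: separating the two processes.** By (6) and Proposition 5, we can choose $n$ and $|z|<\eta$ such that $\int_0^1\omega(t,z)\,dt<\varepsilon$.

This integral is the mass of the minimum of the space-time occupation measures of $Z_t$ and $Z_t+z_t$. Take a Hahn decomposition of their difference, and approximate the indicator of its positive set in $L^1$ of their sum. We obtain $\chi\in C_c^\infty(\mathbb R^{1+2d};[0,1])$ such that
$$\mathcal E(t):=\mathbb E\big[1-\chi(t,Z_t)+\chi(t,Z_t+z_t)\big]\quad\text{satisfies}\quad\int_0^1\mathcal E(t)\,dt\le\varepsilon.$$
Choose $t^*\in[1/2,1]$ with $\mathcal E(t^*)\le2\varepsilon$.

**Step 2: the equation.** Let $\vartheta:\mathbb R\to[0,1]$ be smooth, with $\vartheta=0$ on $(-\infty,\varepsilon/2]$ and $\vartheta=1$ on $[\varepsilon,\infty)$. Put
$$\psi[u]=\chi\,\vartheta(\Delta_wu)+(1-\chi)\,\vartheta(-\Delta_wu).$$
This function takes values in $[0,1]$ and is even in $w$. On $[-1,t^*]$ we solve the backward problem
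$$\partial_tu+v\cdot\nabla_xu+\int\Delta_wu\,\Big(\frac{\lambda}{|w|^{d+\alpha}}+\psi[u]\,\bar\kappa(w)\Big)dw=0,\qquad u(t^*)=\chi(t^*).\tag{15}$$

To do so, let $Y$ be the symmetric stable process with Lévy measure $\lambda|w|^{-d-\alpha}dw$, and set
$$P_tg(x,v)=\mathbb E\,g\Big(x+tv+\int_0^tY_s\,ds,\;v+Y_t\Big).$$
With $F(y)=y\vartheta(y)$, the nonlinear term in (15) is
$$\mathcal N(t,u)=\int\big[\chi F(\Delta_wu)-(1-\chi)F(-\Delta_wu)\big]\bar\kappa\,dw.$$
All derivatives of $F$ of positive order are bounded, and $\bar\kappa\in L^1$. Hence $\mathcal N(t,\cdot)$ is globally Lipschitz on $C_b(\mathbb R^{2d})$, and Picard iteration solves
$$u(t)=P_{t^*-t}\chi(t^*)+\int_t^{t^*}P_{s-t}\,\mathcal N(s,u(s))\,ds.$$
The operators $P_t$, $0\le t\le2$, are uniformly bounded on each $C_b^p$. Moreover, $\|\mathcal N(t,u)\|_{C^p}$ is bounded by a multiple of $\|u\|_{C^p}$ plus a function of $\|u\|_{C^{p-1}}$. Induction on $p$ and Gronwall's inequality bound the iterates in every $C_b^p$. Thus $u$ is smooth in $(x,v)$ with bounded derivatives, is $C^1$ in $t$, and solves (15) classically.

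Now regard $\psi=\psi[u]$ as a given coefficient, so that (15) is linear. The operator $g\mapsto Kg+\int\Delta_wg\,\psi\bar\kappa\,dw$ preserves positivity. The Duhamel series for $e^{K(t^*-t)}u$ and $e^{K(t^*-t)}(1-u)$ therefore show that $0\le u\le1$.

**Step 3: the values at $0$ and $z$.** Put $y=\Delta_wu\in[-1,1]$. We have $y^+-\varepsilon\le F(y)\le y^+$ and $-\bar\kappa y^-\le\kappa_ty\le\bar\kappa y^+$. It follows that
$$-(\chi+\varepsilon)\,\bar\kappa\le(\kappa_t-\psi\bar\kappa)\,y\le(1-\chi+\varepsilon)\,\bar\kappa.\tag{16}$$
The jump compensator of $V$ is even. By Itô's formula and (15), the drift of $u$ along either $Z_t$ or $Z_t+z_t$ is
$$\int(\kappa_t-\psi\bar\kappa)\,\Delta_wu\,dw-\lambda\int_{|w|>\delta}\frac{\Delta_wu}{|w|^{d+\alpha}}\,dw.$$
By (5), the last term has absolute value at most $1/100$. Use the upper bound in (16) along $Z_t$ and the lower bound along $Z_t+z_t$. This gives
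$$u(0,0)\ge\mathbb E\chi(t^*,Z_{t^*})-K\,\mathbb E\int_0^1\big(1-\chi(t,Z_t)\big)dt-K\varepsilon-\tfrac1{100},$$
$$u(0,z)\le\mathbb E\chi(t^*,Z_{t^*}+z_{t^*})+K\,\mathbb E\int_0^1\chi(t,Z_t+z_t)\,dt+K\varepsilon+\tfrac1{100}.$$
Subtracting,
$$u(0,0)-u(0,z)\ge1-2\varepsilon-3K\varepsilon-\tfrac1{50}\ge\tfrac9{10}.$$

**Step 4: rescaling.** Let $r=(\lambda/2)^{1/\alpha}$. For $|t|\le1$ put
$$f(t,x,v)=u(-t/2,\;rx/2,\;-rv).$$
Then $f$ solves (1) with
$$a(t,x,v,w)=1+\lambda^{-1}|rw|^{d+\alpha}\,\bar\kappa(rw)\,\psi(-t/2,\,rx/2,\,-rv,\,rw).$$
This coefficient is even in $w$. It equals $1$ near $w=0$, where $|\Delta_{rw}u|\le\varepsilon/2$, so it has the stated smoothness. By (6),
$$1\le a\le\Lambda:=1+\Lambda_0/\lambda,$$
and $\Lambda$ does not depend on $n$ or $\eta$. The change of variables does not depend on $\eta$ either. Since $\eta$ was arbitrary, the theorem follows. ∎
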